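# Boundary measurements, positive flows, and balls beyond total positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the boundary measurements of weighted graphs with $n$ boundary vertices in several models of statistical mechanics: dimers on non-bipartite plane graphs, dimers and Ising ferromagnets on arbitrary graphs, and percolation and random-cluster models ($q\neq2$) on plane and on arbitrary graphs. In each case we prove that the closure of the set of measurements is homeomorphic to a closed ball, and we find its dimension. The proofs use neither a parametrization nor defining inequalities. They rest on a general theorem about compact sets preserved by a family of positive linear flows.

## 1. Introduction

Lusztig [Lu] defined the totally non-negative part of a flag variety and showed that it is contractible. For the Grassmannian, Postnikov [Po] identified this space with the set of boundary measurements of plane-bipartite graphs. Postnikov, Speyer and Williams [PSW] used the matching polytopes of these graphs to prove that $(Gr_{k,n})_{\ge0}$ is a CW complex, as a step towards the conjecture that it is a regular CW ball.

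That conjecture was proved by Galashin, Karp and Lam [GKL1, GKL2]; see also Bao and He [BH]. The method of [GKL1] shows that the compactified space of planar electrical networks is a ball as well, and Galashin and Pylyavskyy [GP] proved the same for planar Ising ferromagnets.

These three models are exactly solvable. Local moves reduce every network to one with $O(n^2)$ edges, and the measurements are characterized by the signs of certain minors. Much less is known for other models. Extensions to non-bipartite graphs were suggested in [PSW, Section 4] and by Speyer [Sp]. The problem of describing the correlations of arbitrary Ising ferromagnets goes back to Kelly and Sherman [KS].

In this paper we show that the ball theorem holds far beyond the solvable cases, and even without planarity. Write $\mathrm{Cat}_n$ and $\mathrm{Bell}_n$ for the Catalan and Bell numbers.

**Theorem 1.1.** *Let $n\ge2$ and choose a row of Table 1. Let $Y$ be the set of boundary measurements of all networks of that kind with $n$ boundary vertices, and let $X$ be its closure in projective space. Then $X$ is homeomorphic to a closed ball of the dimension shown, and every interior point of this ball belongs to $Y$.*

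| | Model | Graphs | Dimension of $X$ |
|---|---|---|---|
| (a) | Dimers | plane, not necessarily bipartite | $\binom n2$ |
| (b) | Dimers | arbitrary | $2^{n-1}-1$ |
| (c) | Ising ferromagnets | arbitrary | $2^{n-1}-1$ |
| (d) | Random-cluster, $q>0$, $q\ne2$ | plane | $\mathrm{Cat}_n-1$ |
| (e) | Random-cluster, $q>0$, $q\ne2$ | arbitrary | $\mathrm{Bell}_n-1$ |

*Table 1. Bond percolation is the case $q=1$ of (d) and (e).*

The argument of [GKL1] finds one linear flow which moves the whole space into its interior. That it does so is read off from the defining inequalities. We know of no such inequalities for the spaces in Table 1, and we use only the fact that edges can be added at the boundary. These operations give a family of flows preserving $X$. By mixing them generically, we show that $\partial X$ is a topological manifold and that $X$ is a cone over it. As in [GKL2], the Poincaré conjecture finishes the proof.

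Several ingredients have close relatives elsewhere. Contractibility results for invariant sets of Lie semigroups appear in work of San Martin and Santana [SS]. Proposition 3.3 is in the spirit of Sontag's universal nonsingular controls [So], and the graph argument in Proposition 3.4 is the one used for achronal boundaries in Lorentzian geometry. Proposition 4.1 is related to the density theorems for Jones representations of Freedman, Larsen and Wang [FLW] and of Kuperberg [Ku]. We prove it directly, because percolation requires a non-semisimple case.

Section 2 defines the models. Section 3 proves the general theorem, and Section 4 computes the Lie algebra needed for random-cluster models. Section 5 proves Theorem 1.1, and Section 6 records some consequences and limitations.

## 2. Networks and their boundary measurements

A *network* is a finite graph $G$ with positive edge weights $x_e$ and distinct *boundary vertices* $b_1,\dots,b_n$. The other vertices are *internal*. The network is *plane* if it is drawn in a disk with $b_1,\dots,b_n$ in clockwise order on the boundary circle. In each model we define a nonzero vector $Z(G)$ with non-negative coordinates. Its class in projective space is the *boundary measurement* of $G$.

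We use two operations.

- *Adding a bridge* means adding an edge $b_ib_j$. For plane networks we require $j=i+1\le n$.
- *Adding a spike* means attaching a pendant edge to $b_i$. Its free end becomes the new $b_i$, and the old $b_i$ becomes internal.

### 2.1. Dimers

An *almost perfect matching* covers every internal vertex exactly once and every boundary vertex at most once. Its weight is the product of its edge weights. For $S\subseteq[n]$, let $Z_S$ be the total weight of those matchings which cover exactly the boundary vertices indexed by $S$.

In rows (a) and (b) we consider networks with an even number of internal vertices and with $Z\neq0$. Then $Z$ lies in the space $V_{\mathrm{ev}}$ with basis $\{\mathbf e_S:|S|\text{ even}\}$. Adding a spike reduces the odd case to this one.

Define the following operators on the span of all the $\mathbf e_S$.

- $F_i$ sends $\mathbf e_S$ to $\mathbf e_{S\triangle\{i\}}$.
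- $N_i$ fixes $\mathbf e_S$ if $i\in S$, and kills it otherwise.
- $E_{ij}$ sends $\mathbf e_S$ to $\mathbf e_{S\cup\{i,j\}}$ if $i,j\notin S$, and kills it otherwise.

A bridge of weight $t$ acts on $Z$ by $1+tE_{ij}=\exp(tE_{ij})$. A spike of weight $1$ acts by $F_i$. Multiplying all weights at $b_i$ by $e^{\pm t}$ acts by $\exp(\pm tN_i)$. Hence $Y$ is preserved by $\exp(tA)$ for $t\ge0$, where $A$ is any of

$$\pm N_i,\quad E_{ij},\quad F_iE_{ij}F_i,\quad F_jE_{ij}F_j,\quad F_iF_jE_{ij}F_iF_j. \tag{2.1}$$

The last four operators add up to $F_iF_j$.

We will use the following form of Kasteleyn's theorem; see [Sp, Theorems 5 and 6].

**Theorem 2.1.** *If $G$ is plane and $Z_\emptyset\ne0$, there is a real skew-symmetric $n\times n$ matrix $M$ such that $Z_S=Z_\emptyset\operatorname{Pf}(M_S)$ for all even $S$. Here $M_S$ is the principal submatrix indexed by $S$.*

### 2.2. Ising ferromagnets

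For even $S$ put

$$Z_S=\sum_{\sigma:V(G)\to\{\pm1\}}\ \prod_{i\in S}\sigma(b_i)\prod_{e=uv}\exp\bigl(x_e\sigma(u)\sigma(v)\bigr).$$

Expanding the exponentials shows that $Z_S\geq0$. The ratios $Z_S/Z_\emptyset$ are the boundary correlations.

A bridge of weight $t$ acts on $V_{\mathrm{ev}}$ by $\exp(tF_iF_j)$. Up to a common scalar, a spike of weight $x$ at $b_i$ multiplies $Z_S$ by $\tanh x$ when $i\in S$, and fixes the other coordinates. So $Y$ is preserved by the forward flows of

$$-N_i,\qquad F_iF_j. \tag{2.2}$$

### 2.3. Random-cluster models

Fix $q>0$. A set $\omega$ of edges partitions $[n]$ according to which boundary vertices it connects. Let $k(\omega)$ be the number of components of $(V(G),\omega)$ containing no boundary vertex. For a set partition $\pi$ of $[n]$, put

$$Z_\pi=\sum_{\omega\text{ inducing }\pi}q^{k(\omega)}\prod_{e\in\omega}x_e .$$

The probability of $\pi$ in the random-cluster measure is proportional to $q^{|\pi|}Z_\pi$, where $|\pi|$ is the number of blocks. For $q=1$ this is percolation with edge probabilities $x_e/(1+x_e)$.

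The vector $Z$ lies in the space $V_{\mathrm{part}}$ with basis the set partitions. For plane networks it lies in the span $V_{\mathrm{nc}}$ of the noncrossing ones.

Let $J_{ij}$ merge the blocks containing $i$ and $j$. Let $D_i$ split $i$ off as a singleton, and multiply by $q$ if $i$ was already a singleton. A bridge of weight $x$ acts by $1+xJ_{ij}$, and a spike of weight $x$ acts by $x+D_i$. Since $J_{ij}^2=J_{ij}$ and $D_i^2=qD_i$, the set $Y$ is preserved by the forward flows of

$$D_i,\qquad J_{ij}. \tag{2.3}$$

## 3. Positive flows and their invariant sets

Let $A_1,\dots,A_m$ be real $N\times N$ matrices with non-negative off-diagonal entries. Assume that $\tau=\sum A_i$ is *irreducible*, meaning that its nonzero off-diagonal entries form a strongly connected directed graph. Let $\mathfrak g$ be the Lie algebra generated by the $A_i$, and let $H\subseteq GL_N(\mathbb R)$ be the corresponding connected Lie group.

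Let $O\subseteq\mathbb{RP}^{N-1}$ be an $H$-orbit which is an embedded submanifold of dimension $d\ge1$. We regard elements of $\mathfrak g$ as vector fields on $O$. Interiors and boundaries are taken in $O$. Let $\mathbb P_{\ge0}$ be the simplex of points with non-negative coordinates.

**Theorem 3.1.** *Let $X\subseteq O\cap\mathbb P_{\ge0}$ be nonempty and compact, and suppose that $\exp(tA_i)X\subseteq X$ for all $i$ and all $t\ge0$. Then $(X,\partial X)$ is homeomorphic to $(B^d,S^{d-1})$. Any dense subset of $X$ preserved by the same maps contains $\operatorname{int}X$.*

We fix such an $X$ for the rest of the section. Suppose that a curve in $O$ satisfies $\dot x=\sum w_i(t)A_i(x)$, with bounded measurable $w_i\ge0$. The propagator of the corresponding linear equation lies in $H$. By approximation with step functions and the Lie product formula, it is a limit of products of matrices $\exp(tA_i)$ with $t\ge0$. It is therefore a homeomorphism of $O$ which maps $X$ into $X$. Consequently,

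$$\text{such a curve cannot leave }X\text{, or leave }\operatorname{int}X\text{, in forward time.} \tag{3.1}$$

Call $B_1,\dots,B_m$ *admissible* if they are non-negative combinations of the $A_i$ and generate $\mathfrak g$. The next lemma produces elements of $H$ which move $X$ into its interior, and which still do so when the flow times are distorted by bounded factors.

**Lemma 3.2.** *Let $B_1,\dots,B_m$ be admissible. There is a word $i_1,\dots,i_\ell$ such that the map*

$$\Phi(t)=\exp(t_\ell B_{i_\ell})\cdots\exp(t_1B_{i_1})$$

*has the following property. For every $C\geq1$ there are arbitrarily small $a_1,\dots,a_\ell>0$ such that, whenever $a_k/C\le t_k\le Ca_k$ for all $k$, the map $\Phi:\mathbb R^\ell\to H$ is a submersion at $t$ and $\Phi(t)X\subseteq\operatorname{int}X$.*

*Proof.* The one-parameter groups $\exp(\mathbb RB_i)$ generate $H$. So the images of the maps $\Phi$, taken over the countably many words, cover $H$. By Sard's theorem one of these maps is a submersion somewhere. For this word, some minor of $\Phi^{-1}d\Phi$ of size $\dim H$ is a nonzero entire function $\Delta(t)=\sum c_\alpha t^\alpha$.

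Choose positive numbers $\lambda_1,\dots,\lambda_\ell$ which are linearly independent over $\mathbb Q$. Among the $\alpha$ with $c_\alpha\ne0$, a unique $\alpha_0$ minimizes $\lambda\cdot\alpha$. As $\eta\to0^+$,

$$\eta^{-\lambda\cdot\alpha_0}\,\Delta(\eta^{\lambda_1}s_1,\dots,\eta^{\lambda_\ell}s_\ell)\longrightarrow c_{\alpha_0}s^{\alpha_0}$$

uniformly for $s\in[1/C,C]^\ell$. Taking $a_k=\eta^{\lambda_k}$ with $\eta$ small gives the first assertion.

For such $t$, a whole neighborhood of $\Phi(t)$ in $H$ consists of products with positive times, and these map $X$ into $X$. Orbit maps $H\to O$ are open, so $\Phi(t)x\in\operatorname{int}X$ for every $x\in X$. ∎

A *control* is a measurable map $u$ from $[-1,1]$ to the simplex $\{u\in\mathbb R^m_{\ge0}:\sum u_i=1\}$.

**Proposition 3.3.** *Let $B_1,\dots,B_m$ be admissible, let $K\subseteq\partial X$ be compact, and let $f_1,\dots,f_m$ be positive continuous functions on $K$. There is a control $u$ such that no solution of*

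$$\dot x=\sum_i u_i(t)f_i(x)B_i(x) \tag{3.2}$$

*stays in $K$ for a time interval of positive length.*

*Proof.* The controls form a complete metric space under the $L^1$ distance. For a nondegenerate closed interval $I$ with rational endpoints, let $\mathcal U_I$ be the set of controls admitting no solution $I\to K$. By Baire's theorem it suffices to show that each $\mathcal U_I$ is open and dense.

Solutions in $K$ are uniformly Lipschitz. Suppose that $u^{(j)}\to u$ and that each $u^{(j)}$ has a solution $I\to K$. By the Arzelà–Ascoli theorem a subsequence of these solutions converges uniformly. Passing to the limit in the integral form of (3.2) gives a solution for $u$. Hence $\mathcal U_I$ is open.

For density, choose $C$ with $1/C\le f_i\le C$, and take small $a_1,\dots,a_\ell$ from Lemma 3.2. Change a given control on consecutive subintervals of $I$ of lengths $a_1,\dots,a_\ell$, setting $u_{i_k}=1$ on the $k$th one. This change is arbitrarily small in $L^1$. On the $k$th subinterval, a solution lying in $K$ follows the flow of $B_{i_k}$ for a time $t_k\in[a_k/C,Ca_k]$. It therefore ends in $\Phi(t)X\subseteq\operatorname{int}X$, which is disjoint from $K$. So the new control belongs to $\mathcal U_I$. ∎

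We apply this proposition twice, first locally and then globally.

**Proposition 3.4.** *The set $\partial X$ is a closed topological manifold of dimension $d-1$.*

*Proof.* Let $x_0\in\partial X$. Some $A_j$ is nonzero at $x_0$, since otherwise all of $\mathfrak g$ would vanish there. Choose local coordinates $(r,y)\in\mathbb R\times\mathbb R^{d-1}$ centered at $x_0$ with $dr(A_j)>0$. For small $\epsilon>0$, the matrices $B_i=A_j+\epsilon A_i$ are admissible and satisfy $dr(B_i)>0$ on a compact neighborhood $U$ of $x_0$.

Apply Proposition 3.3 with $K=U\cap\partial X$ and $f_i=1/dr(B_i)$. Along every solution of (3.2) in $U$ we then have $\dot r=1$.

Let $c_y(t)$ be the solution with $c_y(0)=(0,y)$. Its $r$-coordinate is $t$. By uniqueness and continuous dependence of solutions, the map $(t,y)\mapsto c_y(t)$ is a continuous injection near $(0,0)$. By invariance of domain it is a chart around $x_0$. In this chart, (3.1) and the choice of $u$ give

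$$c_y(s)\in X\quad\Longrightarrow\quad c_y(t)\in\operatorname{int}X\ \text{ for }t>s. \tag{3.3}$$

Fix a small $a>0$. Since $c_0(0)\in\partial X$, (3.3) shows that $c_0(a)\in\operatorname{int}X$ and $c_0(-a)\notin X$. The same holds for $c_y$ when $y$ is near $0$. By (3.3), there is then exactly one $h(y)\in(-a,a)$ with $c_y(h(y))\in\partial X$. The bounded function $h$ has closed graph, so it is continuous. Thus $\partial X$ is locally the graph of a continuous function of $d-1$ variables. It is compact because $X$ is. ∎

**Proposition 3.5.** *The set $X$ is homeomorphic to the cone over $\partial X$, by a homeomorphism which is the identity on $\partial X$ and sends the apex to a point $p\in\operatorname{int}X$. Moreover, $\partial X$ is homotopy equivalent to $S^{d-1}$.*

*Proof.* Apply Proposition 3.3 with $K=\partial X$, $f_i=1$ and $B_i=\tau+A_i$. These matrices have the same span as the $A_i$, so they are admissible. Let $P(t,s)\in H$ be the propagator from time $s$ to time $t$. By (3.1) and the choice of $u$, we have $P(t,s)X\subseteq\operatorname{int}X$ for $s<t$. The matrix $g=P(1,0)$ has positive entries, because the off-diagonal entries of $\sum u_iB_i$ dominate those of the irreducible matrix $\tau$.

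Define a continuous path $\Gamma:[0,\infty)\to H$ by

$$\Gamma(k+t)=g^kP(1,1-t)\qquad(k\in\mathbb Z_{\ge0},\ 0\le t\le1),$$

and put $X_t=\Gamma(t)X$. For $s<t$ the matrix $\Gamma(s)^{-1}\Gamma(t)$ is a product of forward propagators, so $X_t\subseteq\operatorname{int}X_s$. By the Perron–Frobenius theorem, the sets $g^k\mathbb P_{\ge0}$ shrink to a point $p$. Hence $\bigcap X_t=\{p\}$, and $p$ is interior to every $X_t$.

For $x\in X\setminus\{p\}$, the set $\{t:x\in X_t\}$ is an interval $[0,T]$. The point $x$ is interior to $X_t$ for $t<T$. By continuity of $\Gamma$, it is not interior to $X_T$. So $x$ lies on exactly one of the sets $\Gamma(t)\partial X$. Therefore $(x,t)\mapsto\Gamma(t)x$ extends to a continuous bijection

$$(\partial X\times[0,\infty])/(\partial X\times\{\infty\})\longrightarrow X,$$

which is a homeomorphism by compactness.

Choose concentric coordinate balls $U'\subseteq U$ around $p$ and times $t<t'$ such that $X_{t'}\subseteq U'\subseteq X_t\subseteq U$. After $p$ is removed, the inclusions $X_{t'}\subseteq X_t$ and $U'\subseteq U$ are homotopy equivalences. So the inclusion $U'\setminus\{p\}\to X_t\setminus\{p\}$ has both a left and a right homotopy inverse. Hence $S^{d-1}\simeq\partial X$. ∎

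*Proof of Theorem 3.1.* The topological Poincaré conjecture states that a closed manifold homotopy equivalent to a sphere is homeomorphic to it. It is a theorem in every dimension [Ne, Fr, MT]. By Propositions 3.4 and 3.5, $\partial X$ is a sphere and $X$ is a ball.

Now let $Y\subseteq X$ be dense and invariant, and let $x\in\operatorname{int}X$. Use Lemma 3.2 with $B_i=A_i$ to find a positive $t$ at which $\Phi$ is a submersion, so small that $\Phi(t)^{-1}x\in\operatorname{int}X$. As $t'$ varies near $t$, the points $\Phi(t')^{-1}x$ fill an open subset of $X$. One of them lies in $Y$, and so $x\in Y$. ∎

## 4. The Lie algebra of the Temperley–Lieb generators

Fix a real number $\delta\ne0$ and write $\epsilon=1/\delta$. The Temperley–Lieb algebra $TL_k$ has generators $e_1,\dots,e_{k-1}$ and relations

$$e_i^2=\delta e_i,\qquad e_ie_{i\pm1}e_i=e_i,\qquad e_ie_j=e_je_i\quad(|i-j|\ge2).$$

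We use its standard description by diagrams [RS]. Let $W_k$ be the module spanned by the noncrossing half-diagrams on $k$ points with $\lfloor k/2\rfloor$ arcs. For odd $k$ these have one free strand. There is a symmetric form on $W_k$ given by $\langle v,w\rangle=\delta^{\#\text{loops}}$ on half-diagrams, and each $e_i$ is self-adjoint for it. The form may be degenerate.

Let $|v\rangle\langle w|\in TL_k$ be the diagram with halves $v$ and $w$. Extending bilinearly identifies $W_k\otimes W_k$ with an ideal of $TL_k$, in which

$$e_i|v\rangle\langle w|=|e_iv\rangle\langle w|,\qquad |v\rangle\langle w|e_i=|v\rangle\langle e_iw|,\qquad |v\rangle\langle w|\cdot|v'\rangle\langle w'|=\langle w,v'\rangle\,|v\rangle\langle w'|.$$

The *trace* of $|v\rangle\langle w|$ is $\langle w,v\rangle$.

Let $\mathfrak t\subseteq TL_k$ be the Lie algebra generated by the $e_i$, and let $\mathfrak t'=[\mathfrak t,\mathfrak t]$. Call a subspace $U\subseteq W_k$ *full* if $\mathfrak t'$ contains every traceless element of $U\otimes U$.

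**Proposition 4.1.** *If $\delta^2\ne2$, then $W_{2n}$ is full for all $n\ge2$.*

The space $\mathfrak t'$ is stable under *reflection*, the automorphism $e_i\mapsto e_{k-i}$. It is also stable under *transposition*, the anti-automorphism fixing each $e_i$, which exchanges $|v\rangle\langle w|$ and $|w\rangle\langle v|$. For a generator $e$ and $x\in\mathfrak t$, put

$$L_e(x)=ex(1-\epsilon e),\qquad R_e(x)=(1-\epsilon e)xe.$$

Both lie in $\mathfrak t'$, because $[e,x]=L_e(x)-R_e(x)$ and $[e,[e,x]]=\delta(L_e(x)+R_e(x))$. If $e$ and $f$ are adjacent generators, then $L_e(f)=ef-\epsilon e$, so $ef\in\mathfrak t$.

**Lemma 4.2.** *Suppose that $\langle s,s\rangle\ne0$.*

1. *A subspace $U$ containing $s$ is full provided that $|v\rangle\langle s|\in\mathfrak t'$ for all $v\in U\cap s^\perp$.*
2. *The sum of two full subspaces containing $s$ is full.*

*Proof.* The traceless part of $U\otimes U$ is spanned by $|v\rangle\langle s|$, by $|s\rangle\langle w|$, and by their brackets

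$$\langle s,s\rangle\,|v\rangle\langle w|-\langle w,v\rangle\,|s\rangle\langle s|,$$

for $v,w\in U\cap s^\perp$. Together with transposition, this gives (1). Part (2) follows from (1), since $(U+U')\cap s^\perp=(U\cap s^\perp)+(U'\cap s^\perp)$ when $s\in U\cap U'$. ∎

**Lemma 4.3.** *The space $W_4$ is full. If $\delta^2\neq2$ and $k\ge5$, then $e_1(e_3-e_4)\in\mathfrak t'$.*

*Proof.* Write $a,b,c,d$ for $e_1,e_2,e_3,e_4$. We name half-diagrams by their arcs, starting with $\alpha=\{12,34\}$ and $\alpha'=\{14,23\}$. For $k=4$ or $k=5$, the transpose of $L_c(ab)=acb-\epsilon ac$ is

$$|\alpha'-\epsilon\alpha\rangle\langle\alpha|\in\mathfrak t'. \tag{4.1}$$

By Lemma 4.2(1), the span of $\alpha$ and $\alpha'$ is full. For $k=4$ this span is $W_4$.

For the second assertion we may take $k=5$. The other half-diagrams are $\beta=\{23,45\}$, $\beta'=\{25,34\}$ and $\gamma=\{12,45\}$. Reflection exchanges $\alpha$ with $\beta$ and $\alpha'$ with $\beta'$, and it fixes $\gamma$. The generators act as follows.

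| | $\alpha$ | $\alpha'$ | $\beta$ | $\beta'$ | $\gamma$ |
|---|---|---|---|---|---|
| $a$ | $\delta\alpha$ | $\alpha$ | $\gamma$ | $\alpha$ | $\delta\gamma$ |
| $b$ | $\alpha'$ | $\delta\alpha'$ | $\delta\beta$ | $\beta$ | $\beta$ |
| $c$ | $\delta\alpha$ | $\alpha$ | $\beta'$ | $\delta\beta'$ | $\alpha$ |
| $d$ | $\gamma$ | $\beta$ | $\delta\beta$ | $\beta$ | $\delta\gamma$ |

Applying $R_d$ to (4.1) gives

$$|\alpha'-\epsilon\alpha-\epsilon\beta+\epsilon^2\gamma\rangle\langle\gamma|\in\mathfrak t'. \tag{4.2}$$

Reflect this, apply $R_c$, and multiply by $-\delta$, to obtain

$$|\beta-\epsilon\beta'-\epsilon\gamma+\epsilon^2\alpha\rangle\langle\alpha|\in\mathfrak t'.$$

Applying $L_b$ now gives

$$|(\delta-2\epsilon)\beta+\epsilon^2\alpha'\rangle\langle\alpha-\epsilon\alpha'|\in\mathfrak t'.$$

The element $|\alpha'\rangle\langle\alpha-\epsilon\alpha'|$ is traceless, so it lies in $\mathfrak t'$ by the first paragraph. Since $\delta^2\ne2$, we conclude that $|\beta\rangle\langle\alpha-\epsilon\alpha'|\in\mathfrak t'$. Apply $L_a$, multiply by $-\delta$, and transpose. This yields

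$$|\alpha'-\epsilon\alpha\rangle\langle\gamma|\in\mathfrak t'.$$

Comparing with (4.2), we get $|\beta-\epsilon\gamma\rangle\langle\gamma|\in\mathfrak t'$, and by reflection $|\alpha-\epsilon\gamma\rangle\langle\gamma|\in\mathfrak t'$. By Lemma 4.2(1), the span of $\alpha$ and $\gamma$ is full. In particular $ac-ad=|\alpha\rangle\langle\alpha|-|\gamma\rangle\langle\gamma|$ lies in $\mathfrak t'$. ∎

*Proof of Proposition 4.1.* We use induction on $n$. The case $n=2$ is in Lemma 4.3. Let $n\ge3$ and $W=W_{2n}$.

First we show that $e_1W$ is full. Let $\mathfrak h$ be the Lie algebra generated by $e_3,\dots,e_{2n-1}$, and put

$$\mathfrak j=\{y\in\mathfrak h:\ e_1y\in\mathfrak t'\}.$$

Since $e_1$ commutes with $\mathfrak h$, this is an ideal of $\mathfrak h$. By Lemma 4.3, $e_3\equiv e_4$ modulo $\mathfrak j$. If $e_i\equiv e_{i+1}$, then $[e_{i+1},e_{i+2}]\equiv[e_i,e_{i+2}]=0$. Adjacent generators $e,f$ satisfy

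$$[e,[e,f]]-[f,[f,e]]=2(f-e),$$

so it follows that $e_{i+1}\equiv e_{i+2}$. Thus all the generators of $\mathfrak h$ are congruent, and $[\mathfrak h,\mathfrak h]\subseteq\mathfrak j$. By induction, $[\mathfrak h,\mathfrak h]$ contains the traceless part of $W_{2n-2}\otimes W_{2n-2}$, drawn on the last $2n-2$ strands. Multiplying by $e_1$ shows that $e_1W$ is full.

Next let $e,f$ be adjacent generators. The elements $x=fe-\epsilon e$ and $y=fe-\epsilon f$ lie in $\mathfrak t$ and have square zero. A direct calculation gives

$$(1+x)\,\epsilon e\,(1-x)=fe,\qquad (1+y)\,fe\,(1-y)=\epsilon f.$$

So conjugation by $\exp(y)\exp(x)$ sends $e$ to $f$. It preserves $\mathfrak t'$, the ideal $W\otimes W$, and the trace. It therefore carries $eW\otimes eW=e(W\otimes W)e$ to $fW\otimes fW$. Hence every $e_iW$ is full.

Finally, if $|i-j|\ge2$, then $e_iW\cap e_jW$ contains a half-diagram $s$, and $\langle s,s\rangle=\delta^n\neq0$. These pairs $\{i,j\}$ form a connected graph on $[2n-1]$. Every half-diagram has an arc joining neighboring points, so $W=\sum e_iW$. By Lemma 4.2(2), $W$ is full. ∎

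## 5. The spaces of boundary measurements are balls

*Proof of Theorem 1.1.* Take for the $A_i$ the operators (2.1), (2.2) or (2.3), with $j=i+1$ in the plane cases. They have non-negative off-diagonal entries, and their forward flows preserve $Y$ and hence $X$. To apply Theorem 3.1 we must check irreducibility and find an orbit $O\supseteq X$ of the stated dimension.

In rows (a), (b) and (c), irreducibility holds because the operators $F_iF_{i+1}$ connect all the even subsets.

**Row (a).** Identify $V_{\mathrm{ev}}$ with the even part of $\bigwedge\mathbb R^n$. Let $\psi_i^*$ and $\psi_i$ be the operators of exterior and interior multiplication by the $i$th basis vector. Then $N_i=\psi_i^*\psi_i$. For $j=i+1$, the other four operators in (2.1) are, up to sign,

$$\psi_i^*\psi_j^*,\qquad \psi_i\psi_j^*,\qquad\psi_i^*\psi_j,\qquad\psi_i\psi_j.$$

These are root vectors of $\mathfrak{so}(n,n)$ in the half-spin representation, and they include its Chevalley generators. So $\mathfrak g$ agrees with the image of $\mathfrak{so}(n,n)$ modulo scalars. The orbit $O$ of $[\mathbf e_\emptyset]$ is the variety of real even pure spinors, a compact manifold of dimension $\binom n2$ [Ch].

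If $Z_\emptyset\ne0$, then Theorem 2.1 gives

$$Z=Z_\emptyset\exp\Bigl(\sum_{i<j}M_{ij}\psi_i^*\psi_j^*\Bigr)\mathbf e_\emptyset,$$

so $[Z]\in O$. In general, irreducibility lets us apply finitely many of the flows (2.1) to reach a plane network with $Z_\emptyset\ne0$. These flows belong to $H$, so again $[Z]\in O$. Since $O$ is closed, $X\subseteq O$.

**Rows (b) and (c).** We show that $\tilde{\mathfrak g}=\mathfrak g+\mathbb R\cdot1$ equals $\mathfrak{gl}(V_{\mathrm{ev}})$, so that we may take $O=\mathbb P(V_{\mathrm{ev}})$. This is a standard computation with Pauli matrices.

The algebra $\tilde{\mathfrak g}$ contains all the $F_iF_j$ and all the $\Sigma_i=1-2N_i$. It also contains the product of any two of its elements which anticommute. Let $S$ be even and nonempty, choose $i\in S$, and put $F_S=\prod_{j\in S}F_j$. Multiply $\Sigma_i$ successively by $F_iF_j$ for $j\in S\setminus\{i\}$. At each step the two factors anticommute, so $\Sigma_iF_S\in\tilde{\mathfrak g}$. This element anticommutes with $\Sigma_i$, so $F_S\in\tilde{\mathfrak g}$.

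The $F_S$ form the regular representation of the group of even subsets. They therefore span all diagonal matrices in the basis of characters, which is indexed by $\{\pm1\}^n/\pm$. A Lie algebra containing the diagonal matrices contains the matrix unit for each nonzero off-diagonal entry of each of its members. In the basis of characters, $\Sigma_i$ changes the $i$th sign, and these changes connect all the characters. Hence $\tilde{\mathfrak g}=\mathfrak{gl}(V_{\mathrm{ev}})$.

**Rows (d) and (e).** Let $V$ be $V_{\mathrm{nc}}$ or $V_{\mathrm{part}}$ respectively, and let $\hat0$ be the partition into singletons. The $D_i$ lead from any partition to $\hat0$. In row (e), the $J_{ij}$ lead from $\hat0$ to any partition.

In row (d), we reach a noncrossing $\pi$ from $\hat0$ as follows. Merge the smallest interval containing the block of $1$, and split off the elements outside that block. Then continue in the same way inside each remaining interval of singletons. This proves irreducibility in both rows.

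Put $\delta=\sqrt q$. The operators

$$e_{2i-1}=D_i/\delta,\qquad e_{2i}=\delta J_{i,i+1}$$

satisfy the relations of $TL_{2n}$. Let $\varphi$ be the linear functional on $V$ with $\varphi(\pi)=q^{|\pi|}$. The element $E=e_1e_3\cdots e_{2n-1}$ acts by

$$Ex=\delta^{-n}\varphi(x)\,\hat0.$$

In $TL_{2n}$ we have $E=|s\rangle\langle s|$, where $s=\{12,34,\dots\}$.

Given a noncrossing $\pi$, choose $z\in TL_{2n}$ with $z\hat0=\pi$, and put $c=\langle s,zs\rangle/\langle s,s\rangle$. Then $(z-c)E=|zs-cs\rangle\langle s|$ is traceless. By Proposition 4.1, it acts on $V$ as an element of $\mathfrak g$. Also $E(z-c)E=0$, which gives $\varphi(\pi-c\hat0)=0$. Therefore

$$\pi-\frac{\varphi(\pi)}{\varphi(\hat0)}\,\hat0\ \in\ \mathfrak g\,x\qquad\text{whenever }\varphi(x)\ne0. \tag{5.1}$$

In row (e), (5.1) holds for every $\pi$, because we can renumber the boundary vertices to make $\pi$ noncrossing.

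In both rows, the vectors in (5.1) span $\ker\varphi$. Hence $\mathfrak gx+\mathbb Rx=V$ whenever $\varphi(x)\neq0$. So every point of $\mathbb P_{\ge0}$ has an open orbit. Being connected, $\mathbb P_{\ge0}$ lies in a single open orbit $O$, of dimension $\dim V-1$. ∎

## 6. Consequences and remarks

Every point of $(Gr_{k,n})_{\ge0}$ comes from a graph with $O(n^2)$ edges. The dimensions in Table 1 show that planar percolation admits no such reduction.

**Corollary 6.1.** *In rows (b)–(e), no nonzero homogeneous polynomial vanishes on all boundary measurements. In every row, almost every point of $\operatorname{int}X$ requires a network with at least $\dim X$ edges. For planar percolation this number is $\mathrm{Cat}_n-1$.*

*Proof.* In rows (b)–(e), $Y$ contains an open subset of projective space. There are countably many graphs with fewer than $\dim X$ edges, and the measurements of each form a null set in $O$. ∎

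**Corollary 6.2.** *Let $q\ge3$ be an integer. The closure of the set of joint laws of the $n$ boundary spins in ferromagnetic $q$-state Potts models is a closed ball. This holds both for plane graphs and for arbitrary graphs.*

*Proof.* Define $\theta:V\to\mathbb R^{[q]^n}$ by sending $\pi$ to the indicator function of the colorings which are constant on its blocks. By the Fortuin–Kasteleyn expansion, the boundary law is proportional to $\theta(Z)$.

The map $\theta$ intertwines $J_{ij}$ with a diagonal matrix, and $D_i$ with summation over the $i$th color. These matrices are non-negative, and their sum is irreducible. Applying $\theta$ to $\mathfrak gx+\mathbb Rx=V$ shows that $\theta(X)$ lies in an orbit which is open in $\mathbb P(\theta V)$. Now use Theorem 3.1. ∎

**Remark 6.3.** When $O$ is compact, Theorem 3.1 applies to the whole of $O\cap\mathbb P_{\ge0}$, provided this set is nonempty. The Chevalley generators of $\mathfrak{sl}_n$ acting on $\bigwedge^k\mathbb R^n$ give back the theorem of [GKL1] that $(Gr_{k,n})_{\ge0}$ is a ball. The generators of row (a) show that the even pure spinors with non-negative coordinates form a ball.

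**Remark 6.4.** Our results determine $X$ up to homeomorphism only. They give no cell decomposition and no defining inequalities, and we do not know whether $X$ is semialgebraic in general. We also do not treat connection probabilities at $q=2$, where the proof of Lemma 4.3 breaks down. Spin correlations at $q=2$ are covered by row (c) and, for plane graphs, by [GP].
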